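\documentclass[a4paper,12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[A Roth-type criterion for algebraic independence]{A Roth-type criterion for algebraic independence and prime-representing constants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11J85, 11J68, 11A41}
\keywords{algebraic independence, Roth's theorem, prime-representing constants}

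\begin{abstract}
We prove a criterion for algebraic independence that needs only rational approximations of finite order. Suppose that each of the real numbers $\zeta_1,\ldots,\zeta_s$ has approximations $a_k/q_k$ of order $\mu_j$ with $\log q_{k+1}/\log q_k\to c_j$, where the $c_j$ are pairwise multiplicatively independent. We show that $\Q(\zeta_1,\ldots,\zeta_s)$ has transcendence degree at least $\sum_j\log(\mu_j/2e)/\log c_j$. We also treat every order above $2$, and irregular sequences of approximations. As an application, we obtain algebraically independent prime-representing constants with constant exponent ratios, namely the least $\lambda$ for which the numbers $\lfloor\lambda b^{c^k}\rfloor$ are prime.
\end{abstract}

\maketitle

\section{Introduction}

We write $\N$ for the set of positive integers and $\lfloor x\rfloor$ for the integer part of $x$. Mills \cite{Mills} found a real number $\xi>1$ such that $\lfloor\xi^{3^k}\rfloor$ is prime for all $k\in\N$. For an integer $c\geq2$, let $\xi_c$ be the least $\xi>1$ such that all $\lfloor\xi^{c^k}\rfloor$ are prime. Saito \cite{Saito} proved that $\xi_3$ is irrational and that $\xi_c$ is transcendental for $c\geq4$. He later showed that the Density Hypothesis implies the transcendence of $\xi_3$ \cite{Saito2}.

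Earlier results \cite{AD,ST} concerned $\lfloor\xi^{c_1\cdots c_k}\rfloor$ with unbounded ratios $c_k$, and rested on inequalities of Liouville type. Saito reached bounded ratios by using theorems of Roth type instead. For algebraic independence, the corresponding step has been missing. The theorem of Saito and Takeda \cite{ST} on $r$ independent constants requires $\limsup_k c_{k+1}(c_1\cdots c_k)^{1-r}=\infty$, and Roth's theorem says nothing about a point whose coordinates are transcendental but algebraically dependent. In this paper, we prove a theorem of Roth type for such points.

We first state its consequence for primes. In the expression $\lfloor\lambda\xi^{c^k}\rfloor$, Mills fixes $\lambda=1$ and varies $\xi$. We fix $\xi$ to be an integer $b\geq2$ and vary $\lambda$. For integers $c\geq3$ and $m\geq1$, let
\[
\mathcal V(c,m)=\{\lambda\geq1\colon \lfloor\lambda b^{c^k}\rfloor\text{ is prime for all }k\geq m\}.
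\]
By Lemma~\ref{L:primes}, this set is non-empty once $b^{c^m}$ exceeds an absolute constant. We take the least $m$ for which it is non-empty, and define $\lambda_c$ as its least element. Recall that $c,c'>1$ are \textit{multiplicatively independent} if $\log c/\log c'$ is irrational.

\begin{theorem}\label{T:primes}
Let $c_1,\ldots,c_s\geq3$ be pairwise multiplicatively independent integers. Then
\[
\trdeg\Q(\lambda_{c_1},\ldots,\lambda_{c_s})\geq s-\sum_{j=1}^s\frac{\log(59/19)}{\log c_j}.
\]
\end{theorem}

Thus $\lambda_c$ and $\lambda_{c'}$ are algebraically independent whenever $c,c'\geq10$ are multiplicatively independent. Taking for the $c_j$ the integers that are not perfect powers, we also get $\trdeg\Q(\lambda_3,\ldots,\lambda_N)=N-O(N/\log N)$.

Our main result makes no reference to primes. Fractions need not be in lowest terms.

\begin{theorem}\label{T:main}
Let $c_1,\ldots,c_s>1$ be pairwise multiplicatively independent real numbers, and let $\mu_1,\ldots,\mu_s>1$. Let $\zeta_1,\ldots,\zeta_s$ be real numbers. Suppose that for each $j$ there are fractions $x_{j,k}$ with denominators $q_{j,k}\geq2$ such that, as $k\to\infty$,
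\[
\frac{\log q_{j,k+1}}{\log q_{j,k}}\to c_j\qquad\text{and}\qquad|\zeta_j-x_{j,k}|=q_{j,k}^{-\mu_j+o(1)}.
\]
Then $t=\trdeg\Q(\zeta_1,\ldots,\zeta_s)$ satisfies
\begin{equation}\label{E:main1}
t\geq\sum_{j=1}^s\frac{\log(\mu_j/(2e))}{\log c_j}.
\end{equation}
Furthermore, if $0<\epsilon\leq1$ and $\mu_j\geq2+\epsilon$ for all $j$, then
\begin{equation}\label{E:main2}
t\geq\frac{\epsilon^2}{24}\sum_{j=1}^s\frac1{\log(8c_j/\epsilon)}.
\end{equation}
\end{theorem}

The numbers are algebraically independent as soon as the right-hand side of \eqref{E:main1} exceeds $s-1$. Inequality \eqref{E:main2} shows that every order above Roth's exponent $2$ makes a positive contribution. Here are two examples.

\begin{corollary}\label{C:examples}
Let $s\geq2$, and let $c_1,\ldots,c_s\geq6^s$ be pairwise multiplicatively independent integers. For each $j$, let $\zeta_j$ be either the sum $\sum_{k\geq1}1/\lfloor\xi_{c_j}^{c_j^k}\rfloor$ of the reciprocals of the Mills primes of exponent $c_j$, or the Champernowne number $0.(1)(2)(3)\cdots$ in base $c_j$. Then $\zeta_1,\ldots,\zeta_s$ are algebraically independent.
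\end{corollary}

As in Ridout's theorem \cite{Ridout}, the constants improve when the denominators are powers of one integer. In this case we do not need to know the exact size of the errors.

\begin{theorem}\label{T:digits}
Let $b\geq2$ be an integer and $0<\sigma\leq1$. Let $c_1,\ldots,c_s\geq2$ be pairwise multiplicatively independent integers, and let $\zeta_1,\ldots,\zeta_s\in\R$. Suppose that for each $j$ and all large $k$ there is an integer $a_{j,k}$ coprime to $b$ with $|\zeta_j-a_{j,k}b^{-c_j^k}|\ll b^{-\sigma c_j^{k+1}}$. Then
\[
\trdeg\Q(\zeta_1,\ldots,\zeta_s)\geq s-\sum_{j=1}^s\frac{\log(1+1/\sigma)}{\log c_j}.
\]
\end{theorem}

For instance, let $\mathcal K_c$ be the set of numbers in $[0,1]$ whose $n$th digit in base $b$ is $1$ for $n=c^k$, arbitrary for $c^k/2<n<c^k$ ($k\in\N$), and $0$ otherwise. If $c,c'\geq10$ are multiplicatively independent, then \textit{every} element of $\mathcal K_c$ is algebraically independent of \textit{every} element of $\mathcal K_{c'}$. The free digits have positive lower density, so both sets have positive Hausdorff dimension.

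We next allow irregular approximations. An \textit{approximating sequence} for $\zeta$ is a sequence of fractions $x_k$ with denominators $2\leq q_1<q_2<\cdots$ such that $|\zeta-x_k|$ decreases strictly to $0$. For $C>0$, we define
\[
E_C=\bigcup_k\left\{u\in\R\colon C\log q_k\leq e^u\leq\log\frac1{|\zeta-x_k|}\right\},\qquad
\delta_C=\liminf_{U\to\infty}\frac{|E_C\cap[0,U]|}{U},
\]
where $|E|$ is the Lebesgue measure of $E$. Thus $\delta_C$ is the proportion of scales at which $\zeta$ is approximated to order $C$. We call sequences $(x_{1,k}),\ldots,(x_{s,k})$ \textit{generic} if, for each non-zero $F\in\Q[X_1,\ldots,X_s]$, we have $F(x_{1,k_1},\ldots,x_{s,k_s})\neq0$ whenever all $k_j$ are sufficiently large. The pair $\zeta,\zeta+1$ shows that the next theorem needs a hypothesis of this kind.

\begin{theorem}\label{T:general}
Let $\zeta_1,\ldots,\zeta_s\in\R$ have generic approximating sequences, and let $\delta_C(j)$ be the density attached to the $j$th sequence. Then
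\[
\trdeg\Q(\zeta_1,\ldots,\zeta_s)\geq\sum_{j=1}^s\delta_{2e}(j).
\]
If all denominators are powers of one integer $b$, then $\delta_{2e}$ may be replaced by $\delta_2$.
\end{theorem}

\begin{corollary}\label{C:series}
Let $s\geq2$ and $c\geq6^s$. For $1\leq j\leq s$, let $(a_{j,k})_{k\geq1}$ be integers with $a_{j,1}\geq2$ and $a_{j,k+1}\geq a_{j,k}^c$. Suppose that $|\log(a_{i,k}/a_{j,l})|\to\infty$ as $\min(k,l)\to\infty$, whenever $i\neq j$. Then the $s$ numbers $\sum_k1/a_{j,k}$ are algebraically independent.
\end{corollary}

Criteria for algebraic independence in terms of approximations were given by Schmidt \cite{Schmidt}, Durand \cite{Durand}, Adams \cite{Adams} and Bundschuh \cite{Bundschuh}, among others. All such criteria known to us require approximations of unbounded order. Numbers with approximations of finite order can be treated by Mahler's method \cite{Nishioka} when they come from a functional equation, and the subspace theorem applies to lacunary series with small coefficients \cite{CZ}. The numbers in our theorems need have neither structure.

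We use an auxiliary polynomial in many variables and a weighted order of vanishing, as Roth did \cite{Roth}. Approximations with bounded ratios $\log q_{k+1}/\log q_k$ were exploited by A.~Baker \cite{Baker} and by Adamczewski and Bugeaud \cite{AB} to prove transcendence measures. Our Lemma~\ref{L:zero} plays the part of Roth's lemma. It is related to the Dyson lemma of Esnault and Viehweg \cite{EV} and to Faltings' product theorem \cite{Faltings}, whose proof also compares the order of vanishing with a tangent space.

We emphasize that the method does not reach the constants $\xi_c$ themselves; see Remark~\ref{R:Mills}. In particular, we do not settle the two problems left in \cite{Saito}, the irrationality of $\xi_2$ and the unconditional transcendence of $\xi_3$. We add two questions.

\begin{question}\label{Q:Mills}
Are $\xi_c$ and $\xi_{c'}$ algebraically independent for all large multiplicatively independent integers $c$ and $c'$?
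\end{question}

\begin{question}\label{Q:sharp}
Can $\delta_2$ be replaced by $\delta_C$ for every $C>1$ in Theorem~\ref{T:general}?
\end{question}

\section{Strategy of the proof}

We begin by finding the approximations to $\lambda_c$. The argument adapts Mills' construction and the use of minimality in \cite{ST,Saito}. Let $\theta=21/40$.

\begin{theorem}[Baker, Harman and Pintz {\cite[p.~562]{BHP}}]\label{T:BHP}
For all sufficiently large $x$, the interval $[x,x+x^\theta]$ contains a prime.
\end{theorem}

\begin{lemma}\label{L:primes}
The set $\mathcal V(c,m)$ is non-empty if $b^{c^m}$ exceeds an absolute constant, and it has a least element whenever it is non-empty. Moreover,
\[
0\leq\lambda_c-\lfloor\lambda_cb^{c^k}\rfloor b^{-c^k}\ll b^{-(1-\theta)c^{k+1}}\qquad(k\to\infty).
\]
\end{lemma}

\begin{proof}
Put $n_k=c^k$ and let $B\geq2$ be an integer. Suppose that $b^{n_k}$ is large in terms of $B$, and that $p_k$ is a prime in $[b^{n_k},Bb^{n_k})$. For $X=p_kb^{n_{k+1}-n_k}$ we have
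\[
X^\theta+1\leq2Bb^{\theta n_{k+1}}<b^{2n_{k+1}/3}\leq b^{n_{k+1}-n_k}.
\]
Hence Theorem~\ref{T:BHP} gives a prime $p_{k+1}\geq X$ with
\[
p_{k+1}+1\leq X+2Bb^{\theta n_{k+1}}<(p_k+1)b^{n_{k+1}-n_k}.
\]
Then $p_{k+1}\in[b^{n_{k+1}},Bb^{n_{k+1}})$, so the step can be repeated. Each interval $[p_ib^{-n_i},(p_i+1)b^{-n_i})$ contains the closure of the next one. Their common point $\lambda'$ satisfies
\begin{equation}\label{E:extension}
\lfloor\lambda'b^{n_i}\rfloor=p_i\quad(i\geq k),\qquad1\leq\lambda'\leq p_kb^{-n_k}+2Bb^{-(1-\theta)n_{k+1}}.
\end{equation}
Taking $B=2$ and $k=m$, and choosing $p_m$ by Bertrand's postulate, we get the first assertion. Since the floor function is constant on a right neighbourhood of each point, a non-empty $\mathcal V(c,m)$ contains its infimum.

Finally, take $B>\lambda_c$, a large $k$, and $p_k=\lfloor\lambda_cb^{n_k}\rfloor$. Then $\lfloor\lambda'b^{n_i}\rfloor=\lfloor\lambda_cb^{n_i}\rfloor$ for $i\leq k$, so $\lambda'\in\mathcal V(c,m)$. Therefore $\lambda_c\leq\lambda'$, and \eqref{E:extension} gives the estimate.
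\end{proof}

Large primes are coprime to $b$. Hence Theorem~\ref{T:primes} is the case $\sigma=19/40$ of Theorem~\ref{T:digits}.

We now sketch the proof of the criteria. Suppose that $\zeta_1$ and $\zeta_2$ have approximations of order $\mu$, with $\log q_{k+1}/\log q_k$ roughly $c$, and that they satisfy an equation of degree $D$. The classical method substitutes one pair of approximations into the equation. It succeeds only if $\mu$ is large in terms of $D$.

We use $m$ consecutive approximations to each number instead. We look for a polynomial $P$ in $2m$ variables, of degree roughly $c^m$, that vanishes to high order at $(\zeta_1,\ldots,\zeta_1,\zeta_2,\ldots,\zeta_2)$. The coefficients outnumber the derivatives that must vanish by a factor of about $(\mu/2e)^{2m}$. Because of the equation, each derivative takes values in a $\Q$-space of dimension roughly $Dc^m$, rather than $c^{2m}$. If $(\mu/2e)^2>c$, then $P$ exists for large $m$, whatever $D$ is.

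As usual, $P$ must then vanish to high order at the rational point formed by the approximations. Roth's lemma does not exclude this, since it requires $c$ to be large in terms of $m$. However, $P$ stays fixed while the block of approximations moves to infinity. We may therefore regard the moving block as one point over a large field, and differentiate it. This produces an algebraic relation involving at most one approximation to each number, and such a relation is easy to exclude.

\section{Lemmas and auxiliary results}

Throughout this section, $\zeta_1,\ldots,\zeta_s$ are real numbers and $t=\trdeg\Q(\zeta_1,\ldots,\zeta_s)$. Let $V_D$ be the $\Q$-span of the monomials of degree at most $D$ in these numbers. Its dimension is the affine Hilbert function of their ideal of relations, which is eventually a polynomial of degree $t$. So there is a constant $A\geq1$ with
\begin{equation}\label{E:Hilbert}
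\dim_\Q V_D\leq AD^t\qquad(D\geq1).
\end{equation}
For a polynomial $P$ in $M$ variables and $\beta\in\Z_{\geq0}^M$, we write $P_\beta=\partial^\beta P/\beta!$. For $v,w\in\R_{>0}^M$ and $P\neq0$, let $\ord_vP$ be the least value of $v\cdot\gamma$, and $\deg_wP$ the greatest value of $w\cdot\gamma$, over the monomials $X^\gamma$ of $P$.

The essential feature of the following zero estimate is that it loses nothing as $M$ grows.

\begin{lemma}\label{L:zero}
Let $K$ be a field of characteristic $0$, and let $y\in K^M$, $v,w\in\R_{>0}^M$ and $\rho,H>0$. Let $P\in\Q[X_1,\ldots,X_M]$ be non-zero with $\deg_wP\leq H$. Suppose that $P_\beta(y)=0$ whenever $v\cdot\beta<\rho H$. Then there is a non-empty set $I\subseteq\{1,\ldots,M\}$ such that $(y_i)_{i\in I}$ is algebraically dependent over $\Q$ and
\[
\min_{i\in I}v_i\geq\rho\max_{i\in I}w_i.
\]
\end{lemma}

\begin{proof}
Let $G(U)$ be the non-zero homogeneous component of lowest ordinary degree of $P(y+U)=\sum_\beta P_\beta(y)U^\beta$. Its degree $r$ is positive, and
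\begin{equation}\label{E:G}
\ord_vG\geq\rho H\geq\rho\deg_wG.
\end{equation}
Let $\mathcal D$ be a derivation of $K$. If $|\beta|=r-1$, then $P_\beta(y)=0$. As $P$ has rational coefficients, applying $\mathcal D$ gives $\sum_i(\partial_iP_\beta)(y)\,\mathcal Dy_i=0$. The left-hand side is the coefficient of $U^\beta$ in $\sum_i(\mathcal Dy_i)\,\partial_iG$, so this polynomial is zero. Thus $G$ is invariant under translation by the $K$-space of all vectors $(\mathcal Dy_1,\ldots,\mathcal Dy_M)$. Let $N$ be the space of linear forms in $U$ that vanish on these vectors. Then $G$ is a polynomial in the elements of $N$.

The space $N$ has two chains of subspaces, defined by the conditions $\ord_vz\geq a$ and $\deg_wz\leq a$ for $a\in\R$. Any two chains admit a common adapted basis. Hence there is a basis $z_1,\ldots,z_n$ of $N$ such that every member of either chain is spanned by a subset of the basis. The parts of lowest $v$-weight of the $z_l$ are linearly independent. Indeed, otherwise a non-trivial combination of basis elements of one order $a$ would have order greater than $a$, and would lie in the span of the other basis elements. In the same way, the parts of highest $w$-weight are linearly independent.

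Write $G=\sum_\alpha g_\alpha z^\alpha$. Linearly independent linear forms are algebraically independent, so
\[
\ord_vG=\min_{g_\alpha\neq0}\sum_l\alpha_l\ord_vz_l,\qquad
\deg_wG=\max_{g_\alpha\neq0}\sum_l\alpha_l\deg_wz_l.
\]
Choose $\alpha$ with $g_\alpha\neq0$. Then $\alpha\neq0$, and \eqref{E:G} gives $\sum_l\alpha_l(\ord_vz_l-\rho\deg_wz_l)\geq0$. Hence $\ord_vz_l\geq\rho\deg_wz_l$ for some $l$.

Write $z_l=\sum_{i\in I}a_iU_i$ with all $a_i\neq0$. The set $I$ satisfies the required inequality, and $\sum_{i\in I}a_i\mathcal Dy_i=0$ for every derivation $\mathcal D$. In characteristic $0$, a derivation can take arbitrary values on an algebraically independent family. Therefore $(y_i)_{i\in I}$ is algebraically dependent.
\end{proof}

Let $\kappa>0$. A \textit{$\kappa$-admissible system} consists of a sequence $T_\nu\to\infty$ and, for each $i=1,\ldots,M$, a number $\eta_i\in\{\zeta_1,\ldots,\zeta_s\}$, real numbers $1\leq w_i<\ell_i$, and fractions $y_{i,\nu}$ with denominators $Q_{i,\nu}$. We require the following as $\nu\to\infty$.
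\begin{itemize}
\item[(A1)] $\log Q_{i,\nu}\leq(w_i+o(1))T_\nu$.
\item[(A2)] $|\eta_i-y_{i,\nu}|\leq\exp(-(\ell_i+o(1))T_\nu)$.
\item[(A3)] Let $I$ be a non-empty set of indices with
\begin{equation}\label{E:window}
\min_{i\in I}(\ell_i-w_i)>\kappa\max_{i\in I}w_i.
\end{equation}
Then each non-zero $F\in\Q[X_i\colon i\in I]$ is non-zero at $(y_{i,\nu})_{i\in I}$ for all large $\nu$.
\end{itemize}
We call the system \textit{$b$-adic} if all $Q_{i,\nu}$ are powers of $b$. We write $\eta=(\eta_i)_i$ and $y_\nu=(y_{i,\nu})_i$.

\begin{lemma}\label{L:nopoly}
Consider a $\kappa$-admissible system. Let $\Lambda>1+\kappa$ and $H>0$, and let $P\in\Q[X_1,\ldots,X_M]$ be non-zero. Suppose that either $\sum_iw_i\deg_{X_i}P\leq H$, or the system is $b$-adic and $\deg_wP\leq H$. Then $P_\gamma(\eta)\neq0$ for some $\gamma$ with $\ell\cdot\gamma<\Lambda H$.
\end{lemma}

\begin{proof}
Assume the contrary. We may suppose that $P$ has integer coefficients, and then so does each $P_\beta$. Fix $\beta$ with $(\ell-w)\cdot\beta<(\Lambda-1)H$ and $P_\beta\neq0$. By Taylor's formula and (A2),
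\[
|P_\beta(y_\nu)|=\Bigl|\sum_{\gamma\geq\beta}\binom\gamma\beta P_\gamma(\eta)(y_\nu-\eta)^{\gamma-\beta}\Bigr|
\leq\exp\bigl(-(\Lambda H-\ell\cdot\beta+o(1))T_\nu\bigr).
\]
In the first case, $\prod_iQ_{i,\nu}^{\deg_{X_i}P-\beta_i}$ is a denominator of $P_\beta(y_\nu)$. In the second case, the denominators of the monomials of $P_\beta$ are powers of $b$, and the largest of them is a common denominator. In both cases, (A1) bounds this denominator by $\exp((H-w\cdot\beta+o(1))T_\nu)$. Since $H-w\cdot\beta<\Lambda H-\ell\cdot\beta$, we get $P_\beta(y_\nu)=0$ for all large $\nu$.

Let $K$ be the quotient of the ring $\Q^\N$ by a maximal ideal containing all finitely supported sequences. Let $y_i\in K$ be the class of $(y_{i,\nu})_\nu$. In both cases $\deg_wP\leq H$, so Lemma~\ref{L:zero} applies with $v=\ell-w$ and $\rho=\Lambda-1>\kappa$. It gives a set $I$ satisfying \eqref{E:window} and a non-zero $F$ over $\Q$ with $F((y_i)_{i\in I})=0$. By (A3), this element of $K$ is represented by a sequence with only finitely many zeros. It is therefore invertible, a contradiction.
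\end{proof}

Let $g(x)=(1-e^{-x})/x=\int_0^1e^{-xu}\,du$ for $x>0$. This function is decreasing, and
\begin{equation}\label{E:g}
e^{-x}\leq g(x)\leq\min\left\{\frac1x,\ \exp\left(-\frac x2+\frac{x^2}{24}\right)\right\}.
\end{equation}
The last bound follows from $(\sinh z)/z\leq e^{z^2/6}$ with $z=x/2$.

\begin{proposition}\label{P:key}
For a $\kappa$-admissible system, put $R=\max_i\ell_i$ and
\[
\Omega=t\log(M^2R)+\log A+1.
\]
Then, for every $\tau\in(0,1]$,
\begin{equation}\label{E:key1}
\sum_{i=1}^M\bigl(-\log g(\tau\ell_i/w_i)-\tau(1+\kappa)\bigr)\leq\Omega.
\end{equation}
Moreover,
\begin{equation}\label{E:key2}
\sum_{i=1}^M\log\frac{\ell_i}{Cw_i}\leq\Omega
\end{equation}
holds with $C=(1+\kappa)e$, and with $C=1+\kappa$ if the system is $b$-adic.
\end{proposition}

\begin{proof}
Let $H=M^2R$ and $\Lambda>1+\kappa$. Put $d_i=\lfloor MR/w_i\rfloor$ and
\[
\Gamma=\prod_{i=1}^M\{0,\ldots,d_i\},\qquad\mathcal B=\{\beta\in\Gamma\colon\ell\cdot\beta<\Lambda H\}.
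\]
A polynomial $P$ over $\Q$ with exponents in $\Gamma$ satisfies $\sum_iw_i\deg_{X_i}P\leq H$. Since $w_i\geq1$, its total degree is at most $H$, so $P_\beta(\eta)\in V_H$. Also $P_\beta=0$ for $\beta\notin\Gamma$. By Lemma~\ref{L:nopoly}, the $\Q$-linear map $P\mapsto(P_\beta(\eta))_{\beta\in\mathcal B}$ is injective. Hence \eqref{E:Hilbert} gives
\begin{equation}\label{E:count}
\#\Gamma\leq AH^t\,\#\mathcal B.
\end{equation}
Put $x_i=\tau\ell_i/(MR)$, so that $x_i\leq1/M$ and $x_i(d_i+1)\geq\tau\ell_i/w_i$. Then
\[
\frac{\#\mathcal B}{\#\Gamma}\leq\frac1{\#\Gamma}\sum_{\beta\in\Gamma}e^{\tau\Lambda M-x\cdot\beta}
=\prod_{i=1}^Me^{\tau\Lambda}\frac{g(x_i(d_i+1))}{g(x_i)}
\leq e\prod_{i=1}^Me^{\tau\Lambda}g(\tau\ell_i/w_i).
\]
We combine this with \eqref{E:count} and let $\Lambda\to1+\kappa$ to obtain \eqref{E:key1}. Taking $\tau=1/(1+\kappa)$ and using $g(x)\leq1/x$, we get \eqref{E:key2} with $C=(1+\kappa)e$.

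For a $b$-adic system, we take instead
\[
\Gamma=\{\gamma\in\Z_{\geq0}^M\colon w\cdot\gamma\leq H\},\qquad
\mathcal B=\{\beta\in\Z_{\geq0}^M\colon\ell\cdot\beta<\Lambda H\}.
\]
The second case of Lemma~\ref{L:nopoly} again gives \eqref{E:count}. Attaching the cube $\gamma+[0,1)^M$ to each lattice point $\gamma$ and comparing volumes, we find
\[
\#\Gamma\geq\frac{H^M}{M!\prod_iw_i},\qquad
\#\mathcal B\leq\frac{(\Lambda H+MR)^M}{M!\prod_i\ell_i}\leq\frac{e(\Lambda H)^M}{M!\prod_i\ell_i}.
\]
Letting $\Lambda\to1+\kappa$ completes the proof.
\end{proof}

The next lemma will provide (A3) in Theorems~\ref{T:main} and \ref{T:digits}.

\begin{lemma}\label{L:scales}
Let $c_1,\ldots,c_s>1$ be pairwise multiplicatively independent, and let $B>0$. Let $(f_{j,k})_k$ be positive sequences with $f_{j,k+1}/f_{j,k}\to c_j$. Then there are $T_\nu\to\infty$, indices $k_j(\nu)\to\infty$ and numbers $\alpha_j\geq B$ such that $f_{j,k_j(\nu)}/T_\nu\to\alpha_j$, and such that $\alpha_1c_1^{n_1},\ldots,\alpha_sc_s^{n_s}$ are linearly independent over $\Q$ for every $n\in\Z^s$.
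\end{lemma}

\begin{proof}
Let $Z\subseteq\R^s$ be the set of limits of sequences $(\log(f_{j,k_j(\nu)}/T_\nu))_j$ with $T_\nu\to\infty$. In any such sequence $k_j(\nu)\to\infty$. The set $Z$ is closed. It is non-empty, since each $f_{j,k}$ tends to infinity with bounded ratios. It is invariant under translation by the line $\R(1,\ldots,1)$ and by the lattice $\mathcal L=\prod_j\Z\log c_j$.

The closure of this line in $\R^s/\mathcal L$ is a subtorus, which is the image of a linear subspace $W$. Thus $Z+W=Z$. For $i\neq j$, Kronecker's theorem shows that the subtorus projects onto the two-dimensional torus with coordinates $i,j$. Hence $u_1,\ldots,u_s$ are pairwise distinct linear functions on $W$, and $e^{u_1},\ldots,e^{u_s}$ are linearly independent analytic functions on $W$.

Fix $z\in Z$. For each $a\in\Q^s\setminus\{0\}$ and $n\in\Z^s$, the function $\sum_ja_jc_j^{n_j}e^{z_j+u_j}$ vanishes only on a null subset of $W$. Choose $u$ outside these countably many sets, and put $\alpha_j=e^{z_j+u_j+r}$ with $r$ large.
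\end{proof}

\section{Proofs of Theorems~\ref{T:main} and \ref{T:digits}}

For an approximating sequence, we put $h_k=\log q_k$ and $r_k=\log(1/|\zeta-x_k|)$. We add a subscript $j$ when there are several sequences. Since $0<|x_k-x_{k+1}|\leq2e^{-r_k}$, we have
\begin{equation}\label{E:gap}
r_k\leq h_k+h_{k+1}+\log2.
\end{equation}
If the denominators are powers of $b$, then $q_k$ divides $q_{k+1}$, and so
\begin{equation}\label{E:gapb}
r_k\leq h_{k+1}+\log2.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:main}]
After we omit finitely many terms, each $(x_{j,k})_k$ is an approximating sequence with $r_{j,k}>0$. We have $r_{j,k}/h_{j,k}\to\mu_j$, so \eqref{E:gap} gives $\mu_j-1\leq c_j$. Apply Lemma~\ref{L:scales} with $f_{j,k}=r_{j,k}$ and $B=\max_j\mu_j$. For a pair $i=(j,n)$ with $n\geq0$, put
\[
\eta_i=\zeta_j,\qquad y_{i,\nu}=x_{j,k_j(\nu)+n},\qquad w_i=\alpha_jc_j^n/\mu_j\geq1.
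\]
Then (A1) holds, and
\begin{equation}\label{E:exact}
|\eta_i-y_{i,\nu}|=\exp\bigl(-(\alpha_jc_j^n+o(1))T_\nu\bigr).
\end{equation}

Call a set $I$ of pairs \textit{simple} if it contains at most one pair for each $j$. The conclusion of (A3) holds for every simple $I$. To see this, expand a non-zero $F$ in powers of $X_i-\eta_i$. By \eqref{E:exact} and the linear independence in Lemma~\ref{L:scales}, the non-zero terms have pairwise distinct exponential orders of magnitude at $y_\nu$. One term therefore dominates the rest for large $\nu$.

We prove \eqref{E:main1}. Let $J=\{j\colon\mu_j>2e\}$, which we may assume to be non-empty. Let $L$ be large. We use the pairs $(j,n)$ with $j\in J$ and $0\leq n<m_j=\lfloor L/\log c_j\rfloor$, and put $\ell_i=\mu_jw_i$. Then (A2) holds. If $i=(j,n)$ and $i'=(j,n')$ with $n<n'$, then
\[
\ell_i-w_i=(\mu_j-1)w_i\leq c_jw_i\leq w_{i'}.
\]
So every set satisfying \eqref{E:window} with $\kappa=1$ is simple, and the system is $1$-admissible. The $\alpha_j$ do not depend on $L$, so $M\ll L$ and $R\ll e^L$. By \eqref{E:key2},
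\[
\sum_{j\in J}m_j\log\frac{\mu_j}{2e}\leq tL+O(\log L).
\]
We divide by $L$ and let $L\to\infty$. This gives \eqref{E:main1}, as the terms with $j\notin J$ are not positive.

We next prove \eqref{E:main2}. Let $d_j$ be the least positive integer with $c_j^{d_j}\geq8/\epsilon$, so that $c_j^{d_j}\leq8c_j/\epsilon$. For each $j$, we now use the pairs $(j,n)$ with
\[
n\in\{0,d_j,\ldots,(m_j-1)d_j\},\qquad m_j=\lfloor L/\log(8c_j/\epsilon)\rfloor.
\]
Put $\mu=2+\epsilon$, $\ell_i=\mu w_i$ and $\kappa=\epsilon/4$. Condition (A2) holds because $\mu\leq\mu_j$. For two pairs with the same $j$ and $n<n'$, we have $\ell_i-w_i\leq2w_i\leq\kappa w_{i'}$. Hence the system is $\kappa$-admissible, and again $M\ll L$ and $R\ll e^L$. For $\tau=3\epsilon/\mu^2$, \eqref{E:g} gives
\[
-\log g(\tau\mu)-\tau(1+\kappa)\geq\frac{\tau\epsilon}4-\frac{\tau^2\mu^2}{24}=\frac{3\epsilon^2}{8\mu^2}\geq\frac{\epsilon^2}{24}.
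\]
Thus $(\epsilon^2/24)\sum_jm_j\leq tL+O(\log L)$ by \eqref{E:key1}, and \eqref{E:main2} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:digits}]
Put $x_{j,k}=a_{j,k}b^{-c_j^k}$, and apply Lemma~\ref{L:scales} with $f_{j,k}=c_j^k\log b$ and $B=1$. We may assume that $J=\{j\colon\sigma c_j>1+\sigma\}$ is non-empty. For $i=(j,n)$ with $j\in J$ and $0\leq n<m_j=\lfloor L/\log c_j\rfloor$, put
\[
\eta_i=\zeta_j,\qquad y_{i,\nu}=x_{j,k_j(\nu)+n},\qquad w_i=\alpha_jc_j^n,\qquad\ell_i=\sigma c_jw_i.
\]
Conditions (A1) and (A2) hold. For two pairs with the same $j$ and $n<n'$, we have $\ell_i-w_i<\sigma w_{i'}$. So every set $I$ satisfying \eqref{E:window} with $\kappa=\sigma$ is simple.

Let $p$ be a prime factor of $b$. As the numerators are coprime to $b$, a non-zero term $f_\gamma X^\gamma$ of a polynomial over $\Q$ has $p$-adic valuation
\[
-(w\cdot\gamma+o(1))T_\nu\,v_p(b)/\log b
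\]
at $y_\nu$. For simple $I$, the numbers $w_i$ with $i\in I$ are linearly independent over $\Q$. Hence the terms of a non-zero $F\in\Q[X_i\colon i\in I]$ have distinct valuations for large $\nu$, and (A3) holds. The system is $\sigma$-admissible and $b$-adic, so \eqref{E:key2} gives
\[
\sum_{j\in J}m_j\log\frac{\sigma c_j}{1+\sigma}\leq tL+O(\log L).
\]
We conclude as before by letting $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:examples}]
Write $c=c_j$. Let $p_k=\lfloor\xi_c^{c^k}\rfloor$. The $k$th partial sum of $\sum1/p_k$ has denominator $p_1\cdots p_k$ and error $(1+o(1))/p_{k+1}$. Since $\log p_k\sim c^k\log\xi_c$, Theorem~\ref{T:main} applies with ratio $c$ and order $c-1$.

For the Champernowne number $\zeta$, we use the approximations of Mahler \cite{Mahler}. The integers below $c^k$ occupy the first $N_k=\sum_{i\leq k}i(c-1)c^{i-1}$ digits, and $N_{k+1}/N_k\to c$. Let $x_k$ be the truncation of $\zeta$ after $N_{k-1}$ digits plus
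\[
c^{-N_{k-1}}\sum_{i\geq0}\frac{c^{k-1}+i}{c^{k(i+1)}}=c^{-N_{k-1}}\left(\frac{c^{k-1}}{c^k-1}+\frac1{(c^k-1)^2}\right).
\]
Then $x_k$ has denominator $c^{N_{k-1}}(c^k-1)^2$. The parts of $x_k$ and $\zeta$ beyond the $k$-digit integers are $(1+o(1))c^{-N_k}$ and $(1/c+o(1))c^{-N_k}$, respectively. So the ratio and the order are both $c$.

Since $c\geq36$, we have $2ec/(c-1)<5.6$. In either case, the $j$th term in \eqref{E:main1} exceeds $1-\log6/\log c\geq1-1/s$. Therefore $t>s-1$.
\end{proof}

\section{Proof of Theorem~\ref{T:general}}

\begin{proof}[Proof of Theorem~\ref{T:general}]
Let $C=2e$, or $C=2$ if the denominators are powers of $b$. The set $E_C(j)$ is the union of the intervals
\[
J_{j,k}=[\log(Ch_{j,k}),\log r_{j,k}]\qquad\text{with }r_{j,k}\geq Ch_{j,k}.
\]
For all large $k$ of this kind, \eqref{E:gap} or \eqref{E:gapb} gives $Ch_{j,k+1}\geq\frac32r_{j,k}$. So, for each $j$, these intervals are eventually separated by gaps of length at least $\log(3/2)$.

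Fix $L\geq2$, and put $S(U)=\sum_j|E_C(j)\cap[U,U+L]|$. We claim that
\begin{equation}\label{E:claim}
\limsup_{U\to\infty}S(U)\leq tL+O(\log L).
\end{equation}
Choose $U_\nu\to\infty$ along which $S$ tends to its upper limit. Put $T_\nu=e^{U_\nu}/C$. Only $O(L)$ intervals $J_{j,k}$ meet $[U_\nu,U_\nu+L]$. We list their indices in lexicographic order as $(j(i),k(i,\nu))$ for $1\leq i\leq M$. After passing to a subsequence, we may assume that $M$ and $j(i)$ do not depend on $\nu$, and that the limits
\[
w_i=\lim_{\nu\to\infty}\max\left\{1,\frac{h_{j(i),k(i,\nu)}}{T_\nu}\right\},\qquad
\ell_i=\lim_{\nu\to\infty}\min\left\{Ce^L,\frac{r_{j(i),k(i,\nu)}}{T_\nu}\right\}
\]
exist. We may also assume that $M\geq1$. We have $k(i,\nu)\to\infty$, $Cw_i\leq\ell_i\leq Ce^L$, and
\[
\lim_{\nu\to\infty}S(U_\nu)=\sum_{i=1}^M\log\frac{\ell_i}{Cw_i}.
\]

Put $\eta_i=\zeta_{j(i)}$ and $y_{i,\nu}=x_{j(i),k(i,\nu)}$. Then (A1) and (A2) hold. If $i<i'$ and $j(i)=j(i')=j$, then \eqref{E:gap} gives
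\[
\ell_i-w_i\leq\limsup_{\nu\to\infty}\frac{r_{j,k(i,\nu)}-h_{j,k(i,\nu)}}{T_\nu}\leq\limsup_{\nu\to\infty}\frac{h_{j,k(i',\nu)}}{T_\nu}\leq w_{i'}.
\]
Hence a set satisfying \eqref{E:window} with $\kappa=1$ contains at most one index for each $j$. The sequences are generic, so (A3) holds. Now \eqref{E:key2} proves \eqref{E:claim}.

Summing $S(nL)$ over $0\leq n<N$ and letting $N\to\infty$, we obtain $\sum_j\delta_C(j)\leq t+O((\log L)/L)$. It remains to let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:series}]
Let $x_{j,k}$ be the $k$th partial sum of the $j$th series $\zeta_j$, with denominator $a_{j,1}\cdots a_{j,k}$. Then
\[
h_{j,k}\leq\frac c{c-1}\log a_{j,k},\qquad r_{j,k-1}=\log a_{j,k}+O(1).
\]
Apart from a bounded set, $[0,\infty)\setminus E_{2e}(j)$ is covered by the intervals $[\log r_{j,k-1},\log(2eh_{j,k})]$. For large $k$, the $k$th interval has length less than $\log5.6$, and its left endpoint is at least $k\log c-O(1)$. Thus $\delta_{2e}(j)\geq1-\log5.6/\log c>1-1/s$.

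Suppose that the numbers are algebraically dependent. After renumbering, let $\zeta_1,\ldots,\zeta_n$ be a minimal dependent subfamily. Its transcendence degree is $n-1$, which is less than $\sum_{j\leq n}\delta_{2e}(j)$. By Theorem~\ref{T:general}, its approximating sequences are not generic. Hence some irreducible $F\in\Q[X_1,\ldots,X_n]$ vanishes on a sequence of points $x=(x_{1,k_1},\ldots,x_{n,k_n})$ with $\min_jk_j\to\infty$.

We finish with the dominant-error argument familiar from the criteria of Liouville type. By continuity, $F$ vanishes at $\zeta=(\zeta_1,\ldots,\zeta_n)$. The ideal of relations of $\zeta$ is a prime of height one, so $F$ generates it. By minimality, $F$ involves every variable, and therefore $\partial_jF(\zeta)\neq0$ for all $j$. By the hypothesis on the $a_{j,k}$, we may pass to a subsequence on which one error, say the $j$th, is of larger order than all the others. Then
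\[
F(x)=(1+o(1))\,\partial_jF(\zeta)\,(x_{j,k_j}-\zeta_j)\neq0,
\]
a contradiction.
\end{proof}

\section{Further discussions}

We show that Theorem~\ref{T:general} has the right shape, and that Question~\ref{Q:sharp} cannot be extended to $C<1$.

\begin{proposition}
In the last assertion of Theorem~\ref{T:general}, $\delta_2$ cannot be replaced by $\delta_C$ for any $C<1$. In neither assertion can the sum be multiplied by a constant greater than $1$.
\end{proposition}

\begin{proof}
Let $s\geq2$, let $c>2$ be transcendental, and put $N_m=\lfloor c^m\rfloor$. For $1\leq j\leq s$, define
\[
\zeta_j=\sum_{\substack{m\geq1\\m\equiv j\bmod s}}\ \sum_{N_{m-1}<n\leq N_m}b^{-n}.
\]
Then $\zeta_1+\cdots+\zeta_s$ is rational, so $t\leq s-1$. We approximate $\zeta_j$ by its truncations at $n=N_m$ with $m\equiv j\bmod s$. The numerators are coprime to $b$, and the errors are $b^{-N_{m+s-1}+O(1)}$. Therefore
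\[
\sum_{j=1}^s\delta_C(j)=s-1-\frac{\log C}{\log c}\qquad(1/c\leq C\leq c^{s-1}).
\]
Both statements follow by taking $c$ large, provided that the sequences are generic.

Suppose that a non-zero polynomial vanishes at truncations with indices $m_1,\ldots,m_s\to\infty$. Let $p$ be a prime factor of $b$. Two terms must have the same $p$-adic valuation. So, along a subsequence, $\sum_ja_jc^{m_j}=O(1)$ for a fixed $a\in\Z^s\setminus\{0\}$. We may assume that each difference $m_i-m_j$ is constant or tends to $\pm\infty$. Divide by the largest $c^{m_j}$ with $a_j\neq0$, and pass to the limit. As the $m_j$ are distinct, we obtain a non-trivial algebraic equation for $c$, a contradiction.
\end{proof}

\begin{remark}\label{R:Mills}
We explain the difficulty of Question~\ref{Q:Mills}. The primes $\lfloor\lambda_cb^{c^k}\rfloor$ give rational approximations to the fixed number $\lambda_c$. In contrast, the primes $\lfloor\xi_c^{c^k}\rfloor$ approximate the moving numbers $\xi_c^{c^k}$. If $(\xi,\xi')$ lies on a curve, then $(\xi^n,\xi'^{\,n'})$ lies on a curve whose degree in general grows with $n$ and $n'$. The constant $A$ in \eqref{E:Hilbert} is then unbounded as the block of approximations moves to infinity. So we can no longer keep the polynomial $P$ fixed, which Lemma~\ref{L:nopoly} requires.
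\end{remark}

\end{document}
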